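\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\bfF{{\mathbf F}} \def\bfx{{\mathbf x}} \def\bfy{{\mathbf y}} \def\bfz{{\mathbf z}}
\def\bfu{{\mathbf u}} \def\bfv{{\mathbf v}} \def\bfa{{\mathbf a}}
\def\vx{\overline{\mathbf x}} \def\vxi{\overline{\xi}} \def\vtet{\overline{\theta}}
\def\bfalp{{\boldsymbol\alpha}} \def\bfbet{{\boldsymbol\beta}}
\def\dbF{{\mathbb F}} \def\dbQ{{\mathbb Q}} \def\dbZ{{\mathbb Z}} \def\dbE{{\mathbb E}}
\def\calA{{\mathscr A}} \def\calG{{\mathscr G}} \def\calS{{\mathscr S}}
\def\grC{{\mathfrak C}} \def\grE{{\mathfrak E}} \def\grL{{\mathfrak L}} \def\grM{{\mathfrak M}}
\def\eps{\varepsilon} \def\le{\leqslant} \def\ge{\geqslant}
\DeclareMathOperator{\Ent}{Ent} \DeclareMathOperator{\mes}{mes}

\begin{document}
\title[Multidimensional Weyl sums]{Exact exponents in mean value estimates\\ for multidimensional Weyl sums}
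\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We determine the exact exponent of growth of the $2s$-th moment of the Weyl sum attached to any translation-dilation invariant system in $d$ variables, whatever its rank and degree, provided that $s\ge 1000d^2\log(2d)$. The exponent is a maximum over pairs of rational subspaces. It can be smaller than that supplied by decoupling over any completion of $\dbQ$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:1}
In one dimension, mean values of Weyl sums are governed by two families of solutions, the diagonal ones and those predicted by local densities. In higher dimensions solutions may also gather on linear subspaces, and whether a subspace can contribute depends on its field of definition. A decoupling inequality concerns a single place of $\dbQ$, and cannot distinguish a rational subspace from one defined only over the completion. Our purpose is to supply a global argument that makes this distinction, and so to find the exact exponent for the general systems of Parsell, Prendiville and Wooley \cite{PPW}.

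Let $\bfF=(F_1,\ldots,F_r)$ be a reduced translation-dilation invariant system of forms in $d$ variables; the definition is recalled in \S\ref{sec:2}. Write $k_j=\deg F_j$, and let $k=\max k_j$ be the degree and $K=k_1+\ldots+k_r$ the weight of $\bfF$. Denote by $J_s(X)=J_s(X;\bfF)$ the number of solutions of
\begin{equation}\label{1.1}
\bfF(\bfx_1)+\ldots+\bfF(\bfx_s)=\bfF(\bfy_1)+\ldots+\bfF(\bfy_s)
\end{equation}
with $\bfx_i,\bfy_i\in\dbZ^d\cap[1,X]^d$. The main theorem of \cite{PPW}, namely Theorem 2.1 there, states that when $s\ge r(k+1)$, one has
\begin{equation}\label{1.2}
J_s(X;\bfF)\ll X^{2sd-K+\eps}\quad\text{for each $\eps>0$}.
\end{equation}
Implicit constants may depend on $s$, $\bfF$ and $\eps$.

Let $H'\subseteq H$ be subspaces of $\dbQ^d$, of dimensions $h'$ and $h$. Consider those linear combinations of $F_1,\ldots,F_r$ whose restriction to $H$ is invariant under translation by $H'$. They form a space having a basis of forms, and we define $K(H',H)$ to be $K$ minus the sum of the degrees in such a basis. Put
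\begin{equation}\label{1.3}
\lambda_s=\lambda_s(\bfF)=\max_{H'\subseteq H\subseteq\dbQ^d}\bigl(d+(s-1)h+sh'-K(H',H)\bigr).
\end{equation}
The pairs $(0,\dbQ^d)$ and $(\dbQ^d,\dbQ^d)$ give the familiar exponents $sd$ and $2sd-K$.

\begin{theorem}\label{theorem1.1}
Let $\bfF$ be a reduced translation-dilation invariant system of dimension $d$, and let $s$ be a natural number with $s\ge 1000d^2\log(2d)$. Then for each $\eps>0$,
$$X^{\lambda_s}\ll J_s(X;\bfF)\ll X^{\lambda_s+\eps}.$$
\end{theorem}

The condition on $s$ involves neither the rank nor the degree. To compare this with \cite{PPW}, let $s_0=s_0(\bfF)$ be the least natural number $s$ with $\lambda_s=2sd-K$, that is, for which
\begin{equation}\label{1.4}
K-K(H',H)\le(s-1)(d-h)+s(d-h')\quad(H'\subseteq H\subseteq\dbQ^d).
\end{equation}
Evidently $K/d\le s_0\le K\le rk$.

\begin{theorem}\label{theorem1.2}
The estimate \eqref{1.2} holds when $s\ge\max\{s_0,1000d^2\log(2d)\}$, and fails when $s<s_0$. In particular, for every system of weight $K\ge1000d^3\log(2d)$, it holds if and only if $s\ge s_0$.
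\end{theorem}

Since \cite{PPW} appeared, sharp estimates valid for all $s$ have been found for several classes of systems. The case $d=1$ is due to Wooley \cite{Woo1,Woo2} and to Bourgain, Demeter and Guth \cite{BDG}. Guo and Zhang \cite{GZ} treated the system of all monomials of degree at most $k$, and Guo \cite{Guo} the systems generated by a binary cubic form. Guo and Zorin-Kranich \cite{GZK} handled the monomials subject to a bound on the total degree and on the degree in each variable, and raised the problem of general systems. The work closest to Theorem \ref{theorem1.1} is that of Guo, Oh, Zhang and Zorin-Kranich \cite{GOZZ}, who found the sharp decoupling exponent for all quadratic systems. In our notation, their upper bound for $J_s(X)$ has the exponent \eqref{1.3} with $k=2$, but with the maximum taken over \emph{real} subspaces.

The field of definition matters. Identify $\dbQ^4$ with $\dbQ(\sqrt{13},\sqrt{17})$, and regard the four embeddings of this field as linear forms $z_1,\ldots,z_4$. Let $\bfF_l$ be a basis for the integral forms of positive degree having degree at most $l$ in each $z_i$. For this system $r(k+1)\sim4l^5$.

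\begin{theorem}\label{theorem1.3}
When $l$ is large, the estimate \eqref{1.2} holds for $\bfF_l$ if and only if $s>l^5-\frac12l^4$.
\end{theorem}

We shall see that over every completion $\dbQ_v$ there is a hyperplane $H'=H$ violating \eqref{1.4} for all $s\le l^3(l+1)^2$. A decoupling inequality over $\dbQ_v$ must accommodate functions concentrated over this hyperplane, so that none yields Theorem \ref{theorem1.3}.

One further pair of variables gives an asymptotic formula. This was obtained for $s\ge r(k+1)+1$ in \cite[Corollary 11.2]{PPW}.

\begin{theorem}\label{theorem1.4}
Suppose that $k\ge2$ and $s\ge\max\{s_0,1000d^2\log(2d)\}+1$. Then there are positive numbers $\grC$ and $\nu$, depending on $s$ and $\bfF$, with
$$J_s(X;\bfF)=\grC X^{2sd-K}+O(X^{2sd-K-\nu}).$$
\end{theorem}

One would like to have Theorem \ref{theorem1.1} for every $s$. We prove the lower bound in this generality, but not the upper bound. Thus finitely many $s$ remain in each dimension, and for systems with $r(k+1)<1000d^2\log(2d)$ the theorem of \cite{PPW} is not superseded. The hypothesis on $s$ is used only in Lemma \ref{lemma4.3}.

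The proof of the upper bound has three parts. Suppose that $J_s(X)$ is too large, and take a typical point at which the Weyl sum is large. Call a residue class significant if it makes a substantial contribution to the sum there. First, by comparing many primes, we show that after a refinement the $s$-tuples of significant classes are Zariski dense in an irreducible symmetric variety, and that this variety has dense integral points. The comparison rests, like Gallagher's larger sieve \cite{Gal}, on the fact that a non-zero integer has few prime factors. Second, we show that the generic point of such a variety satisfies a Brascamp--Lieb condition with the rational exponent $\lambda_s$. Third, we show that this condition, holding modulo one prime, forces the point to lie in a set too small to be typical. The last step is a $p$-adic entropy version of the interplay between orthogonality and ball inflation in \cite{BD,BDG}, though it needs no induction on the degree. As in \cite{GOZZ}, we use Brascamp--Lieb inequalities that are not scale invariant. Entropy has recently been used in decoupling in a different way; see \cite{OR}.

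In \S\ref{sec:2} we fix notation and discuss examples, and \S\ref{sec:3} contains the lower bound. The algebra occupies \S\ref{sec:4}, the $p$-adic iteration \S\ref{sec:5}, and the comparison of primes \S\ref{sec:6}. We complete the proofs in \S\ref{sec:7}.

\section{Translation-dilation invariant systems}\label{sec:2}
Following \cite[\S2]{PPW}, a system $\bfF$ of linearly independent forms of positive degree in $\dbZ[z_1,\ldots,z_d]$ is \emph{reduced translation-dilation invariant} when
\begin{equation}\label{2.1}
\bfF(\bfz+\bfx)=C(\bfx)\bfF(\bfz)+\bfF(\bfx),
\end{equation}
for some lower unitriangular matrix $C(\bfx)$ with entries in $\dbZ[\bfx]$. Writing $\partial_\bfv$ for the derivative in the direction $\bfv$, we have for $l\ge1$ the relation
\begin{equation}\label{2.2}
\partial_{\bfv_1}\cdots\partial_{\bfv_l}\bfF(\bfx)=C(\bfx)\,\partial_{\bfv_1}\cdots\partial_{\bfv_l}\bfF({\mathbf 0}).
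\end{equation}
Over any ring, let $T^l(\bfx)$ be the span of those columns of $C(\bfx)$ whose index $j$ satisfies $k_j\le l$. By homogeneity, the vector \eqref{2.2} is a combination of the columns with $k_j=l$.

The definition of $K(H',H)$ makes sense over any field of characteristic zero. A form $G$ of degree $l$ is $H'$-invariant on $H$ precisely when $\partial_\bfu\partial_{\bfv_2}\cdots\partial_{\bfv_l}G=0$ for all $\bfu\in H'$ and $\bfv_i\in H$. Hence
\begin{equation}\label{2.3}
K(H',H)=\sum_{l=1}^kl\,n_l,
\end{equation}
where $n_l$ is the dimension of the span of the corresponding vectors $\partial_\bfu\partial_{\bfv_2}\cdots\partial_{\bfv_l}\bfF({\mathbf 0})$.

If the linear forms of $\bfF$ all vanish at $\bfv$, then $\partial_\bfv\bfF=0$ by \eqref{2.2}. After a unimodular change of variables, therefore, $\bfF$ becomes a system $\bfF'$ in $d'\le d$ variables whose linear forms have rank $d'$. For a suitable constant $c$ one has $J_s(X;\bfF)\ll X^{2s(d-d')}J_s(cX;\bfF')$. Adjoining the missing directions to $H'$ and $H$ shows that $\lambda_s(\bfF)\ge\lambda_s(\bfF')+2s(d-d')$. Also, the upper bound in Theorem \ref{theorem1.1} is trivial when $k=1$. In proving it we may thus assume that
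\begin{equation}\label{2.4}
\text{$k\ge2$ and the linear forms of $\bfF$ have rank $d$.}
\end{equation}

We give two examples.\vskip.1cm

\noindent{\it (a) Binary systems.} Let $d=2$ and assume \eqref{2.4}. Let $m$ be the largest integer for which the span of $\bfF$ contains the $m$th power of a non-zero rational linear form. Pairs with $h\le1$ contribute at most $2s$ to \eqref{1.3}, and so
$$\lambda_s=\max\{2s,\ 3s-K+\tfrac12m(m+1),\ 4s-K\}.$$
This applies in particular to systems generated by a binary form of any degree.\vskip.1cm

\noindent{\it (b) The biquadratic system $\bfF_l$.} The polynomials of degree at most $l$ in each $z_i$ form a space that is Galois stable and translation invariant. Thus $\dbZ$-bases for its integral forms, listed by increasing positive degree, satisfy \eqref{2.1}. Here $d=4$, $r=(l+1)^4-1$, $k=4l$ and $K=2l(l+1)^4$.

Let $H$ be the kernel of a linear form $L$ involving exactly $m$ of the $z_i$. A multiple $LG$ lies in our space precisely when $G$ has degree at most $l-1$ in each of these $m$ variables, and at most $l$ in the others. Consequently
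\begin{equation}\label{2.5}
K-K(H,H)=l^m(l+1)^{4-m}(2l+1-m/2).
\end{equation}
A rational linear form has the shape ${\rm Tr}(ax)$, and so has $m=4$. For $h=h'=3$, the condition \eqref{1.4} therefore reads $2s>l^4(2l-1)$. When $l$ is large this implies all other instances of \eqref{1.4}. Indeed, if $h=4$ and $h'\ge1$, then the left hand side is $O(l^4)$, since the invariant forms depend on at most three variables, and it vanishes when $h'=4$. In the remaining cases the right hand side is at least $3s-1>K$. Thus Theorem \ref{theorem1.3} follows from Theorem \ref{theorem1.2}.

On the other hand, one of $13$, $17$ and $221$ is a square in each $\dbQ_v$, so that some form $z_i+z_j$ is defined over $\dbQ_v$. For its kernel, \eqref{2.5} equals $2l^3(l+1)^2$. This justifies the remark following Theorem \ref{theorem1.3}.

\section{Lower bounds}\label{sec:3}
The following construction extends that of \cite[Theorem 3.1]{PPW}, where coordinate subspaces are used. For quadratic systems it is the arithmetic counterpart of the examples in \cite{GOZZ}.

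\begin{theorem}\label{theorem3.1}
For every natural number $s$, one has $J_s(X;\bfF)\gg X^{\lambda_s}$.
\end{theorem}

\begin{proof}
Fix $H'\subseteq H\subseteq\dbQ^d$. Choose a basis of integral forms for the span of $\bfF$ that extends a basis of those which are $H'$-invariant on $H$. The degrees of the additional forms $G$ have sum $K(H',H)$. There are $\gg X^{sh}$ tuples $(\bfx_1,\ldots,\bfx_s)$ of integral points of $H\cap[-X/4,X/4]^d$. Classify them by the cosets $\bfx_i+H'$ and the sums $\sum_iG(\bfx_i)$. There are $O(X^{s(h-h')+K(H',H)})$ classes, and two tuples in the same class form a solution of \eqref{1.1}. Cauchy's inequality therefore gives $\gg X^{s(h+h')-K(H',H)}$ solutions. Translating by $\gg X^{d-h}$ integral points of $[X/3,2X/3]^d$ that are distinct modulo $H$ completes the proof.
\end{proof}

Theorem \ref{theorem1.2} is immediate from Theorems \ref{theorem1.1} and \ref{theorem3.1}. Until the end of the proof of Theorem \ref{theorem1.1} we assume \eqref{2.4}, and that $s\ge1000d^2\log(2d)$.

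\section{Transversality on symmetric varieties}\label{sec:4}
Let $\dbF$ be a field. With a point $\bfx\in\dbF^d$ and a subspace $H\subseteq\dbF^d$ we associate the flag
$$E^0=0,\qquad E^1=\{\partial_\bfv\bfF(\bfx):\bfv\in H\},\qquad E^l=T^l(\bfx)\quad(l\ge2),$$
so that $E^l=\dbF^r$ for $l\ge k$. When $\sigma\ge0$ and $M$ is a subspace of $\dbF^r$, put
\begin{equation}\label{4.1}
\phi_\sigma(M;\bfx,H)=\sigma\dim(M\cap E^1)-\sum_{l=0}^{k-1}\dim\bigl(M/(M\cap E^l)\bigr).
\end{equation}
Apart from the term $-k\dim M$, this is a non-negative combination of functions $\dim(M\cap E)$. It therefore satisfies
\begin{equation}\label{4.2}
\phi_\sigma(M\cap M')+\phi_\sigma(M+M')\ge\phi_\sigma(M)+\phi_\sigma(M').
\end{equation}
A \emph{configuration} over $\dbF$ consists of points $\bfx_1,\ldots,\bfx_s\in\dbF^d$ and subspaces $H_1,\ldots,H_s\subseteq\dbF^d$ of a common dimension $h$. We call it \emph{transverse} when
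\begin{equation}\label{4.3}
d+(s-1)h+\frac1s\sum_{i=1}^s\phi_s(M;\bfx_i,H_i)\le\lambda_s\quad\text{for all $M\subseteq\dbF^r$}.
\end{equation}

Write $\vx=(\bfx_1,\ldots,\bfx_s)$. An ideal $I\subset\dbZ[\vx]$ will be called \emph{admissible} if it is prime, is invariant under permutations of the $s$ blocks, and contains every polynomial that vanishes at all of its integral zeros. Fix such an ideal. In this section $\vx$ denotes its generic zero, $\kappa_j=\dbQ(\bfx_1,\ldots,\bfx_j)$, and $\dbF$ is an algebraic closure of $\kappa_s$. For $i\le j$, let
$$H_{ij}=\{\bfv\in\dbF^d:\text{$\nabla_iG(\vx)\cdot\bfv=0$ for all $G\in I\cap\dbZ[\bfx_1,\ldots,\bfx_j]$}\},$$
where $\nabla_i$ is the gradient in the $i$th block. By symmetry $h_j=\dim H_{ij}$ is independent of $i$, and plainly $H_{i,j+1}\subseteq H_{ij}$.

We first consider subspaces that do not depend on the point at which they are tested. The argument is the classical prolongation property of higher fundamental forms (see \cite{GH}).

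\begin{lemma}\label{lemma4.1}
If $M\subseteq\dbF^r$ is defined over $\kappa_{j-1}$, then
$$d+(s-1)h_j+\phi_s(M;\bfx_j,H_{jj})\le\lambda_s.$$
\end{lemma}

\begin{proof}
We may work over $\kappa_j$. Put $H=H_{jj}$ and $H'=\{\bfu\in H:\partial_\bfu\bfF(\bfx_j)\in M\}$, so that $\dim(M\cap E^1)=\dim H'$ by \eqref{2.4}. For each $\bfv\in H$ there is a derivation $D_\bfv$ of $\kappa_j$ over $\kappa_{j-1}$ with $D_\bfv\bfx_j=\bfv$, and it preserves $M$. Hence, for $\bfu\in H'$ and $\bfv_2,\ldots,\bfv_l\in H$, the space $M$ contains
$$D_{\bfv_l}\cdots D_{\bfv_2}\partial_\bfu\bfF(\bfx_j)\equiv C(\bfx_j)\,\partial_\bfu\partial_{\bfv_2}\cdots\partial_{\bfv_l}\bfF({\mathbf 0})\pmod{T^{l-1}(\bfx_j)}.$$
Writing $M^l=M\cap T^l(\bfx_j)$, we see that $\dim(M^l/M^{l-1})\ge n_l$, in the notation of \eqref{2.3}. Since $E^l\subseteq T^l(\bfx_j)$, the sum in \eqref{4.1} is at least
$$\sum_{l=0}^{k-1}\dim(M/M^l)=\sum_{l=1}^kl\dim(M^l/M^{l-1})\ge K(H',H).$$
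Finally, the integral zeros of $I$ are Zariski dense. Specialising at a suitable one turns $H'\subseteq H$ into a pair of rational subspaces with the same dimensions and the same $n_l$. The lemma now follows from \eqref{1.3}.
\end{proof}

For $1\le j\le s$ and $\sigma\ge0$, define
$$g_j(M;\sigma)=\frac1j\sum_{i=1}^j\phi_\sigma(M;\bfx_i,H_{ij})\quad\text{and}\quad\Phi_j(\sigma)=\max_{M\subseteq\dbF^r}g_j(M;\sigma).$$
By \eqref{4.2}, a sum of two maximising subspaces is maximising. As in the construction of Harder--Narasimhan filtrations, there is thus a largest maximising subspace $M_j(\sigma)$. It is stable under every automorphism of $\dbF$ permuting $\bfx_1,\ldots,\bfx_j$, and in particular it is defined over $\kappa_j$.

Call a subspace $M$ \emph{$j$-symmetric} if it is stable under all automorphisms of $\dbF$ that permute $\bfx_1,\ldots,\bfx_j$ and fix the other blocks. Every permutation arises in this way, so the dimensions occurring in $\phi_\sigma(M;\bfx_i,H_{ij})$ are then independent of $i\le j$. In particular $g_j(M;\sigma)$ is an affine function of $\sigma$ with integer coefficients and slope in $[0,d]$. Applying this to $M_j(\sigma)$, we see that $\Phi_j(s)$ is an integer, and that $\Phi_j$ is convex and piecewise affine with integral slopes in $[0,d]$. Applying it to $M_{j+1}(\sigma)$, and noting that \eqref{4.1} increases with $H$, we find that
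\begin{equation}\label{4.4}
\Phi_{j+1}(\sigma)\le g_j(M_{j+1}(\sigma);\sigma)\le\Phi_j(\sigma).
\end{equation}

\begin{lemma}\label{lemma4.2}
Suppose that $s/2\le j<s$ and $h_j=h_{j+1}$. Suppose also that $\Phi_j$ is affine on $[\sigma-\rho,\sigma+\rho]\subseteq[0,s]$, and that $\Phi_j(\sigma)-\Phi_{j+1}(\sigma)<\rho$. Then $M_j(\sigma)=M_{j+1}(\sigma)$.
\end{lemma}

\begin{proof}
Write $M=M_j(\sigma)$ and $M'=M_{j+1}(\sigma)$. For $i\le j$ we have $H_{ij}=H_{i,j+1}$; let $E_i^1$ be the associated member of the flag. By \eqref{4.2} and \eqref{4.4},
$$g_j(M\cap M';\sigma)\ge g_j(M';\sigma)>\Phi_j(\sigma)-\rho.$$
An affine function lying below $\Phi_j$, whose slope differs by at least $1$ from $\Phi_j'(\sigma)$, is at most $\Phi_j(\sigma)-\rho$ at $\sigma$. The subspaces $M$, $M'$ and $M\cap M'$ are $j$-symmetric, and so all three give the same slope. Thus $M\cap E_i^1=M'\cap E_i^1$ for $i\le j$.

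The space $M$ is the sum of these intersections, since otherwise replacing it by their sum would increase $g_j$. Hence $M\subseteq M'$. Let $m=\dim(M'/M)$. On passing from $M$ to $M'$, the quantity \eqref{4.1} falls by at least $2m$ at each of the first $j$ points, because of the terms $l=0$ and $l=1$. At $\bfx_{j+1}$ it rises by at most $(\sigma-1)m$. Since $M'$ maximises $g_{j+1}$ and $\sigma-1<2j$, we must have $m=0$.
\end{proof}

\begin{lemma}\label{lemma4.3}
The configuration $(\bfx_i,H_{is})_{1\le i\le s}$ is transverse over $\dbF$.
\end{lemma}

\begin{proof}
Put $\eta_j=d+(s-1)h_j+\Phi_j(s)-\lambda_s$. These integers are non-increasing in $j$, and are at most $sd$ since $\lambda_s\ge sd$. Suppose, contrary to the assertion, that $\eta_s\ge1$.

Let $T\le sd$ be a power of $2$, and put $\ell=T/d$. Consider the indices $j$ with
\begin{equation}\label{4.5}
s/2\le j<s,\qquad h_j=h_{j+1},\qquad T\le\eta_j<2T.
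\end{equation}
For such $j$, and $s-\ell<\sigma<s$, one has $M_j(\sigma)\ne M_{j+1}(\sigma)$. For otherwise this common subspace $M$ would be both $(j+1)$-symmetric and defined over $\kappa_j$, and Lemma \ref{lemma4.1} would give
$$\Phi_j(\sigma)=\phi_\sigma(M;\bfx_{j+1},H_{j+1,j+1})\le\lambda_s-d-(s-1)h_j.$$
This implies $\eta_j\le\Phi_j(s)-\Phi_j(\sigma)<d\ell=T$, contrary to \eqref{4.5}.

The interval $[s-\ell,s]$ splits into at most $d+1$ pieces on which $\Phi_j$ is affine. By Lemma \ref{lemma4.2}, the difference $\Phi_j(\sigma)-\Phi_{j+1}(\sigma)$ is at least the distance from $\sigma$ to the nearer endpoint of its piece. Cauchy's inequality therefore yields
$$\int_{s-\ell}^s(\Phi_j(\sigma)-\Phi_{j+1}(\sigma))\,{\rm d}\sigma\ge\frac{\ell^2}{4(d+1)}.$$
If $j_0$ is the least index satisfying \eqref{4.5}, then by \eqref{4.4} the sum of these integrals is at most
$$\int_{s-\ell}^s(\Phi_{j_0}(\sigma)-\Phi_s(\sigma))\,{\rm d}\sigma\le\int_{s-\ell}^s\bigl(\eta_{j_0}-\eta_s+d(s-\sigma)\bigr)\,{\rm d}\sigma\le\tfrac52T\ell.$$
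Hence at most $10d(d+1)$ indices satisfy \eqref{4.5}. There are at most $\log_2(2sd)$ values of $T$, and at most $d$ indices with $h_j\ne h_{j+1}$. Thus
$$\tfrac12(s-1)\le d+10d(d+1)\log_2(2sd),$$
which is false for $s\ge1000d^2\log(2d)$.
\end{proof}

\begin{lemma}\label{lemma4.4}
There is a polynomial $\Delta\in\dbZ[\vx]\setminus I$ with the following property. Let $p$ be a prime, and let $\vxi\in\dbF_p^{ds}$ be a zero of $I$ with $\Delta(\vxi)\ne0$. Then the points $\xi_i$ and the spaces
$$H_i=\{\bfv\in\dbF_p^d:\text{$\nabla_iG(\vxi)\cdot\bfv=0$ for all $G\in I$}\}$$
form a transverse configuration over $\dbF_p$.
\end{lemma}

\begin{proof}
In defining $H_i$ it suffices to use finitely many generators of $I$. Consider the points of ${\rm Spec}(\dbZ[\vx]/I)$ at which this construction gives a transverse configuration over the algebraic closure of the residue field. By Chevalley's theorem they form a constructible set. It contains the generic point by Lemma \ref{lemma4.3}, and hence contains a non-empty principal open set.
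\end{proof}

\section{The iterative process}\label{sec:5}
We begin by converting \eqref{4.3} into an inequality for Shannon entropy, which we denote by $\Ent$. When $\omega$ is a random vector in $\dbF_p^r$ and $E$ is a subspace, let $\omega|_E$ be the restriction to $E$ of the form $\bfz\mapsto\omega\cdot\bfz$, and put
$$\delta(E)=(\dim E)\log p-\Ent(\omega|_E).$$
Note that $0\le\delta(E)\le\delta(\dbF_p^r)\le r\log p$. The next lemma is Christ's Brascamp--Lieb inequality for finite abelian groups \cite{Chr}, in the entropy form of \cite{CC}. We include the short proof by convolution (compare \cite{BJ}).

\begin{lemma}\label{lemma5.1}
Let $E_i^l$ be the flags of a transverse configuration over $\dbF_p$. Then for every random vector $\omega$,
$$\frac1s\sum_{i=1}^s\Bigl(s\delta(E_i^1)-\sum_{l=0}^{k-1}\bigl(\delta(\dbF_p^r)-\delta(E_i^l)\bigr)\Bigr)\le(\lambda_s-d-(s-1)h)\log p.$$
\end{lemma}

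\begin{proof}
Up to an additive constant, the left hand side has the shape $\Psi(\omega)=k\Ent(\omega)-\sum_Ec_E\Ent(\omega|_E)$, with $c_E\ge0$. If $\omega_1$ and $\omega_2$ are independent, then the chain rule, and the fact that conditioning lowers entropy, show that
$$\Psi(\omega_1)+\Psi(\omega_2)\le\Psi(\omega_1+\omega_2)+\Psi(\omega_1\mid\omega_1+\omega_2).$$
The last term is an average of values of $\Psi$, so a sum of independent maximisers is a maximiser. Translate a maximiser so that its support contains $0$. Its convolution powers converge to the uniform distribution on a subspace $M^\perp$, which is therefore a maximiser too. For this distribution $\delta(E)=\dim(M\cap E)\log p$, and the claim reduces to \eqref{4.3}.
\end{proof}

Put
$$\Lambda=\limsup_{X\to\infty}\frac{\log J_s(X)}{\log X}\le2sd,$$
and suppose from now on, with a view to a contradiction, that $\Lambda>\lambda_s$. For $\calA\subseteq\dbZ^d$, write
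$$f(\bfalp;\calA)=\sum_{\bfx\in\calA\cap[1,X]^d}e(\bfalp\cdot\bfF(\bfx)),\qquad e(z)=e^{2\pi iz}.$$
A \emph{class} modulo $m$ is a coset of $m\dbZ^d$ in $\dbZ^d$, and points of $\dbF_p^d$ are viewed as classes modulo $p$. By orthogonality and \eqref{2.1}, the $2s$-th moment of $f(\bfalp;\calA)$ over $[0,1)^r$ is at most $J_s(X)$, and is at most $J_s(X/m+1)$ when $\calA$ lies in a class modulo $m$.

Let $\xi\in\dbF_p^d$, and let $H\subseteq\dbF_p^d$ have dimension $h$. A set of classes modulo $p^B$ inside $\xi$ is \emph{tangent to $H$} if there are $d-h$ integral polynomials that vanish modulo $p^B$ on all of these classes, and whose gradients at $\xi$ have common kernel $H$ in $\dbF_p^d$.

\begin{lemma}\label{lemma5.2}
There is a number $c_0=c_0(s,\bfF)$ with the following property. Let $N\ge2$ be an integer and put $B=kN$. Let $p$ be a prime, large in terms of $\bfF$, with $p^B\le X$ and $J_s(Y)\le pY^\Lambda$ for $1\le Y\le X$. Let $(\xi_i,H_i)$ be a transverse configuration over $\dbF_p$, let $\calA_i\subseteq\xi_i$, and let $A>0$. Denote by $\grE$ the set of $\bfalp\in[0,1)^r$ such that, for every $i$, one has $|f(\bfalp;\calA_i)|\ge A$ and the set
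$$\calS_i(\bfalp)=\{\theta\bmod p^B:|f(\bfalp;\calA_i\cap\theta)|\ge Ap^{-(r+3d)B}\}$$
is tangent to $H_i$. Then
$$A^{2s}\mes(\grE)\le p^{c_0-\frac12(\Lambda-\lambda_s)\log N}X^\Lambda.$$
\end{lemma}

\begin{proof}
Implicit constants in this proof depend only on $s$ and $\bfF$. We may suppose that \eqref{2.4} holds modulo $p$. Let $\Omega=(\dbZ/p^B\dbZ)^r$, fix $\bfalp$, and let $\grE_\bfalp$ be the set of $\bfbet\in\Omega$ with $\bfalp+\bfbet/p^B\in\grE$ modulo $1$. Suppose that its density $\mu(\bfalp)$ in $\Omega$ is positive. Take $\bfbet$ uniformly at random in $\grE_\bfalp$, and write $\dbE$ for expectation. The sets $\calS_i=\calS_i(\bfalp+\bfbet/p^B)$ do not depend on $\bfbet$.

For $0\le u<B$, let $\omega_u\in\dbF_p^r$ be the digit of $\bfbet$ in position $B-u-1$. Let $\delta_u(E)$ be the quantity $\delta(E)$ for $\omega_u$, with the entropy conditioned on all lower digits. By averaging, Lemma \ref{lemma5.1} holds for each $\delta_u$, and the chain rule gives
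\begin{equation}\label{5.1}
\log\mu(\bfalp)=-\sum_{0\le u<B}\delta_u(\dbF_p^r).
\end{equation}
A function $g\ge0$ on $\Omega$ has an expansion in the characters $e(\bfbet\cdot\bfz/p^B)$. Let $g^{(u)}$ be the part with frequencies $\bfz\in p^u\Omega$, which is the average of $g$ over the top $u$ digits. Suppose that $g>0$ on $\grE_\bfalp$, and that every frequency of $g^{(u)}$ has the shape $p^u\bfz$ with $\bfz\bmod p\in E$. When the lower digits are fixed, $g^{(u)}/g^{(u+1)}$ is then a function of $\omega_u|_E$ having uniform mean $1$. Jensen's inequality therefore gives
\begin{equation}\label{5.2}
\dbE\log g^{(u)}\le\dbE\log g^{(u+1)}+\delta_u(E).
\end{equation}

Fix $i$ for the moment. We locate the relevant frequencies. Let $1\le b\le N$, and suppose that $\bfy$ and $\bfy+p^b\bfz$ lie in classes belonging to $\calS_i$. Let $\widetilde H\subseteq\dbZ_p^d$ be the common kernel of the gradients at $\bfy$ of the polynomials in the definition of tangency. It is a direct summand reducing to $H_i$. Since $2b\le B$, Taylor's formula shows that $\bfz\in\widetilde H+p^b\dbZ_p^d$. In particular $\bfz\bmod p\in H_i$, and it follows by induction that $\calS_i$ meets at most $p^{hb}$ classes modulo $p^b$. The flag $\widetilde E^l$ associated with $\bfy$ and $\widetilde H$ consists of direct summands of $\dbZ_p^r$ reducing to $E_i^l$, and \eqref{2.1} gives
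\begin{equation}\label{5.3}
\bfF(\bfy+p^b\bfz)-\bfF(\bfy)=C(\bfy)\bfF(p^b\bfz)\in\sum_{l=1}^kp^{lb}\widetilde E^l.
\end{equation}
Using a basis adapted to the flag, one sees that any element of this last lattice which is divisible by $p^u$ lies in $p^u\widetilde E^{\lfloor u/b\rfloor}+p^{u+1}\dbZ_p^r$.

For a class $\zeta$ modulo $p^b$, put
$$g_\zeta(\bfbet)=\sum_{\theta\in\calS_i,\ \theta\subseteq\zeta}f(\bfalp;\calA_i\cap\theta)\,e(\bfbet\cdot\bfF(\theta)/p^B).$$
This differs from $f(\bfalp+\bfbet/p^B;\calA_i\cap\zeta)$ by at most $Ap^{-(r+2d)B}$. Define
$$S_b=\sum_{\zeta\bmod p^b}|g_\zeta|^2\quad\text{and}\quad V_b=\sum_{\zeta\bmod p^b}|g_\zeta|^{2s}.$$
Then $S_1\ge A^2/4$ on $\grE_\bfalp$, and $S_b^s\le p^{(s-1)hb}V_b$ by H\"older's inequality. Because the linear forms of $\bfF$ have rank $d$ modulo $p$, one has $S_u^{(u)}=S_u$ and $S_u^{(u+1)}=S_{u+1}$ for $1\le u<N$. Thus \eqref{5.2} and \eqref{5.3} yield
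\begin{equation}\label{5.4}
\dbE\log S_1\le\dbE\log S_b+\sum_{1\le u<b}\delta_u(E_i^1).
\end{equation}
The frequencies of each $|g_\zeta|^{2s}$ lie in a lattice \eqref{5.3}, and so likewise
\begin{equation}\label{5.5}
\dbE\log V_b\le\log V_b^{(B)}+\sum_{0\le u<B}\delta_u(E_i^{\lfloor u/b\rfloor}).
\end{equation}
Here $V_b^{(B)}$ is the mean of $V_b$ over $\Omega$. Let
$$U_b(\bfalp)=p^{-rB}\sum_{\bfbet\in\Omega}\ \sum_{j=1}^s\ \sum_{\zeta\bmod p^b}|f(\bfalp+\bfbet/p^B;\calA_j\cap\zeta)|^{2s}.$$
A single point of $\grE_\bfalp$ shows that $U_b(\bfalp)\ge p^{-rB}(Ap^{-dB})^{2s}$, whence
$$V_b^{(B)}\ll U_b(\bfalp)+p^{dB}(Ap^{-(r+2d)B})^{2s}\ll U_b(\bfalp).$$
Combining these estimates with \eqref{5.1}, we obtain
\begin{align}
\log(A^{2s}\mu(\bfalp))\le{}&\log U_b(\bfalp)+(s-1)hb\log p+s\sum_{1\le u<b}\delta_u(E_i^1)\notag\\
&-\sum_{l=0}^{k-1}\ \sum_{lb\le u<(l+1)b}\bigl(\delta_u(\dbF_p^r)-\delta_u(E_i^l)\bigr)+O(1).\label{5.6}
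\end{align}

Now multiply by $b^{-2}$ and sum over $1\le b\le N$. The subtracted terms with $u=0$ or $u>N$ are non-negative, and may be discarded. Since $\sum_{b>y}b^{-2}=y^{-1}+O(y^{-2})$, for $1\le u\le N$ and $0\le l<k$ one has
$$\sum_{\substack{1\le b\le N\\ lb\le u<(l+1)b}}b^{-2}=\frac1u+O\Bigl(\frac1{u^2}+\frac1N\Bigr).$$
The main term does not depend on $l$. Thus, up to a total error $O(\log p)$, the quantities $\delta_u$ occur with weight $1/u$ in exactly the combination of Lemma \ref{lemma5.1}. Put $Z=\sum_{b\le N}b^{-2}$ and $L=\sum_{b\le N}b^{-1}$. Averaging over $i$, we deduce that
$$Z\log(A^{2s}\mu(\bfalp))\le\sum_{b\le N}b^{-2}\log U_b(\bfalp)+(\lambda_s-d)L\log p+O(\log p).$$
The integral of $\mu$ over $[0,1)^r$ is $\mes(\grE)$, and that of $U_b$ is at most
$$sp^{db}J_s(X/p^b+1)\ll p^{1-(\Lambda-d)b}X^\Lambda.$$
Exponentiating, and applying H\"older's inequality with weights $b^{-2}/Z$, therefore gives
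$$A^{2s}\mes(\grE)\le p^{O(1)-(\Lambda-\lambda_s)L/Z}X^\Lambda.$$
The lemma follows, since $L\ge\log N$ and $Z\le2$.
\end{proof}

\section{The conditioning process}\label{sec:6}
We now construct an admissible ideal. Put $c_1=(3d+5)s$, and fix $N\ge2$ so large that
\begin{equation}\label{6.1}
\tfrac12(\Lambda-\lambda_s)\log N\ge c_0+2sc_1+2ds+d^2s+4.
\end{equation}
Let $B=kN$, and enumerate the finite subsets of $\dbZ[\vx]$ as $\calG_1,\calG_2,\ldots$.

For each natural number $n$, we choose $X$ sufficiently large in terms of $n$ in such a way that, with $R=X^{1/(nB)}$, one has
$$J_s(X)\ge R^{-1/2}X^\Lambda\quad\text{and}\quad J_s(Y)\le RY^\Lambda\quad(1\le Y\le X).$$
This is possible by the definition of $\Lambda$. By a dyadic dissection there is a number $A\ge1$ such that the set $\grL$ of $\bfalp\in[0,1)^r$ with $|f(\bfalp;\dbZ^d)|\ge A$ satisfies
\begin{equation}\label{6.2}
A^{2s}\mes(\grL)\ge R^{-1}X^\Lambda\ge R^{-2}J_s(X).
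\end{equation}

A \emph{tuple} modulo $m$ is an $s$-tuple $\vtet$ of classes modulo $m$. Given a finite set $\calG\subset\dbZ[\vx]$ and a prime $p$, let $W_p(\bfalp;\vtet,\calG)$ be the sum of $e(\bfalp\cdot\sum_i\bfF(\bfx_i))$ over those $\bfx_i\in\theta_i\cap[1,X]^d$ for which $p\mid G(\vx)$ for all $G\in\calG$.

\begin{lemma}\label{lemma6.1}
There is a point $\bfalp\in\grL$ with the following properties.
\begin{enumerate}
\item[(a)] For every $m$ and every class $\theta$ modulo $m$, one has $|f(\bfalp;\theta)|\le R^2m^{d+1}A$.
\item[(b)] If $j\le n$, and a tuple $\vtet$ modulo $m$ contains no common integral zero of $\calG_j$, then
$$\sum_p|W_p(\bfalp;\vtet,\calG_j)|^2\le R^4m^{ds+2}A^{2s}.$$
\item[(c)] The point $\bfalp$ lies in none of the sets $\grE$ of Lemma \ref{lemma5.2}, formed with $Ap^{-c_1}$ in place of $A$, for which $R\le p\le R^n$ and the $\calA_i$ are classes to a common modulus $mp$ with $m<p$.
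\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{6.2} and Markov's inequality, (a) fails for a given $\theta$ on a set of measure at most $R^{-2}m^{-2d-2}\mes(\grL)$.

In (b), the integral of $|W_p|^2$ counts solutions of \eqref{1.1} with $\vx\in\vtet$ and $p\mid G(\vx)$ for all $G\in\calG_j$. One of these integers $G(\vx)$ is non-zero, so each solution is counted for $O_n(\log X)$ primes. The sum in (b) thus has integral at most $RJ_s(X)$. For given $j$ and $\vtet$, therefore, (b) fails on a set of measure at most $R^{-1}m^{-ds-2}\mes(\grL)$.

In (c), for each $p$ there are at most $p^{1+2ds+d^2s}$ choices for the classes and the configuration. By Lemma \ref{lemma5.2}, \eqref{6.1} and \eqref{6.2}, the corresponding sets $\grE$ have total measure at most $p^{-3}R\mes(\grL)$.

Summing over all choices, the excluded set has measure $O(nR^{-1}\mes(\grL))$, which is less than $\mes(\grL)$ when $X$ is large.
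\end{proof}

Fix such a point for each $n$, and fix a non-principal ultrafilter on the natural numbers. From now on classes, moduli and primes are sequences indexed by $n$, as are $X$, $R$, $A$ and $\bfalp$. Statements about them are understood to hold for a set of $n$ belonging to the ultrafilter. Polynomials, and the constants in $O(1)$, do not depend on $n$.

A class $\theta$ is \emph{significant} if its modulus is at most $R^{O(1)}$ and $|f(\bfalp;\theta)|\ge AR^{-O(1)}$. A tuple is significant if all its entries are, and it \emph{lies in} a class if all its entries do. The class $\dbZ^d$ is significant. By the triangle inequality, a significant class modulo $m$ contains a significant class modulo any prescribed multiple of $m$ of size $R^{O(1)}$.

The next lemma transfers non-vanishing from one modulus to nearly all primes.

\begin{lemma}\label{lemma6.2}
Let $\calG\subset\dbZ[\vx]$ be finite, and let $\vtet$ be a significant tuple modulo $m$ containing no common integral zero of $\calG$. Then all but $R^{O(1)}$ primes $p$ exceed $\max\{R,m\}$ and have the following property. There exist $\vxi\in\dbF_p^{ds}$ and $G\in\calG$ with
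$$G(\vxi)\ne0\quad\text{and}\quad|f(\bfalp;\theta_i\cap\xi_i)|\ge Ap^{-c_1}\quad(1\le i\le s).$$
\end{lemma}

\begin{proof}
Put $W=\prod_if(\bfalp;\theta_i)$, so that $|W|\ge A^sR^{-O(1)}$. By Lemma \ref{lemma6.1}(b), all but $R^{O(1)}$ primes satisfy
$$|W_p(\bfalp;\vtet,\calG)|\le\tfrac12|W|,\qquad p>\max\{R,m\},\qquad|W|\ge2(A/p)^s.$$
The difference $W-W_p$ is the sum of $\prod_if(\bfalp;\theta_i\cap\xi_i)$ over those $\vxi\in\dbF_p^{ds}$ which are not common zeros of $\calG$. One of these products therefore has modulus at least $p^{-ds-s}A^s$. By Lemma \ref{lemma6.1}(a), each of its factors has modulus at most $p^{2d+4}A$, and the required lower bounds follow.
\end{proof}

By Chebyshev's estimate we may take $p\le R^{O(1)}$ here, and the same prime may be used in any fixed number of applications of the lemma. The classes $\theta_i\cap\xi_i$ are then significant.

When $\theta$ is significant, let $I(\theta)$ be the ideal of those $G\in\dbZ[\vx]$ that vanish at every significant tuple lying in $\theta$, modulo the modulus of that tuple. This ideal is invariant under permutations of the blocks, and can only grow when $\theta$ shrinks. Since $\dbZ[\vx]$ is Noetherian, we may choose $\theta_0$ so that $I=I(\theta_0)$ is maximal among these ideals. Then
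\begin{equation}\label{6.3}
I(\theta)=I\quad\text{for every significant $\theta\subseteq\theta_0$}.
\end{equation}

\begin{lemma}\label{lemma6.3}
Every significant tuple lying in $\theta_0$ contains an integral zero of $I$, and $I$ is admissible.
\end{lemma}

\begin{proof}
If the first assertion failed, then Lemma \ref{lemma6.2}, applied to a finite set of generators of $I$, would produce a significant tuple in $\theta_0$ at which some generator does not vanish. This contradicts the definition of $I$.

In particular $I$ has integral zeros, and is proper. If $G\notin I$, then $G$ fails to vanish at some significant tuple in $\theta_0$, and hence at an integral zero of $I$. It remains to show that $I$ is prime.

Let $G_1,G_2\notin I$, put $D=\deg G_2$, and let $t=\binom{D+d}{d}$. We form an $s$-ary tree of significant classes, with root $\theta_0$ and $t+1$ levels. The children of a node $\theta$ are the entries of a significant tuple in $\theta$ at which $G_1$ does not vanish. Such a tuple exists by \eqref{6.3}. Similarly, each node contains a significant tuple at which $G_2$ does not vanish. By Lemma \ref{lemma6.2} there is a single prime $p\le R^{O(1)}$ for which we may attach to each node a significant tuple lying in it, with modulus divisible by $p$, at which $G_2$ is non-zero modulo $p$.

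Let $\Xi(\theta)$ be the set of entries of the tuples attached to $\theta$ and its descendants. Let $V(\theta)\subseteq\dbF_p^t$ be the span of the vectors of monomials of degree at most $D$, evaluated at the members of $\Xi(\theta)$ modulo $p$. These spaces are non-zero, and they decrease along each branch. They cannot decrease strictly through $t+1$ levels. Hence there is a node $\theta$, with children $\theta_1,\ldots,\theta_s$, such that $V(\theta_i)=V(\theta)$ for all $i$.

Now $G_2$ is a multilinear form in the monomial vectors of the $s$ blocks, and this form is not identically zero on $V(\theta)^s=V(\theta_1)\times\ldots\times V(\theta_s)$. There are thus classes $\zeta_i\in\Xi(\theta_i)$ with $G_2(\zeta_1,\ldots,\zeta_s)\not\equiv0\pmod p$. Refine them to significant classes with a common modulus, and take an integral zero $\vx$ of $I$ in the resulting tuple. Then $G_2(\vx)\ne0$, and also $G_1(\vx)\ne0$ because $\bfx_i\in\theta_i$. Hence $G_1G_2\notin I$.
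\end{proof}

\section{The mean value estimate and an asymptotic formula}\label{sec:7}
\begin{proof}[Proof of Theorem \ref{theorem1.1}]
By Theorem \ref{theorem3.1}, it suffices to refute the supposition $\Lambda>\lambda_s$. Let $I$ be the admissible ideal of Lemma \ref{lemma6.3}, and let $\Delta\notin I$ be supplied by Lemma \ref{lemma4.4}. There is a significant tuple $\vtet$ in $\theta_0$, modulo $m$ say, at which $\Delta$ does not vanish. Lemma \ref{lemma6.2} provides a prime $p$ with $\max\{R,m\}<p\le R^{O(1)}$, and a point $\vxi\in\dbF_p^{ds}$ with $\Delta(\vxi)\ne0$, such that the classes $\calA_i=\theta_i\cap\xi_i$ satisfy
$$|f(\bfalp;\calA_i)|\ge Ap^{-c_1}\quad(1\le i\le s).$$
These classes form a significant tuple in $\theta_0$, so that $\vxi$ is a zero of $I$. The configuration $(\xi_i,H_i)$ of Lemma \ref{lemma4.4} is therefore transverse. Let $h=\dim H_i$.

In each $\calA_j$ choose a significant class modulo $mp^B$, represented by $\bfy_j$. Form $\calS_i(\bfalp)$ as in Lemma \ref{lemma5.2}, with $Ap^{-c_1}$ in place of $A$. For any choice of $\theta\in\calS_i(\bfalp)$, the class $\calA_i\cap\theta$ is significant. By the definition of $I$, for each of finitely many generators $G$ of $I$, the polynomial
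$$\bfz\mapsto G(\bfy_1,\ldots,\bfy_{i-1},\bfz,\bfy_{i+1},\ldots,\bfy_s)$$
thus vanishes modulo $p^B$ on every member of $\calS_i(\bfalp)$. The gradients of these polynomials at $\xi_i$ have common kernel $H_i$, and we may select $d-h$ of them with the same common kernel. Hence $\calS_i(\bfalp)$ is tangent to $H_i$ for every $i$. Since $p\le R^n$ for large $n$, this contradicts Lemma \ref{lemma6.1}(c). We conclude that $\Lambda\le\lambda_s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1.4}]
Write $f(\bfalp)=f(\bfalp;\dbZ^d)$, put $\tau=1/(2r+4)$, and let $X^\tau\le Q\le2X^\tau$. Let $\grM(Q)$ be the union, modulo $1$, of the boxes
$$|q\alpha_j-a_j|\le QX^{-k_j}\quad(1\le j\le r),$$
with $1\le q\le Q$ and $(q,\bfa)=1$. For large $X$ these are disjoint, with total measure $O(Q^{r+1}X^{-K})$. On such a box, splitting into classes modulo $q$ gives
$$f(\bfalp)=q^{-d}\sum_{\bfx\bmod q}e(\bfa\cdot\bfF(\bfx)/q)\int_{[0,X]^d}e\bigl((\bfalp-\bfa/q)\cdot\bfF(\bfz)\bigr)\,{\rm d}\bfz+O(QX^{d-1}).$$
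After rescaling, it follows that
$$\int_{\grM(Q)}|f(\bfalp)|^{2s}\,{\rm d}\bfalp=X^{2sd-K}\bigl(\grC(Q)+O(Q^{r+2}X^{-1})\bigr),$$
where $\grC(Q)$ is non-decreasing in $Q$ and independent of $X$.

By \cite[Theorem 10.4]{PPW}, when $\sigma>0$ is small enough, the inequality $|f(\bfalp)|\ge X^{d-\sigma}$ forces $\bfalp\in\grM(X^\tau)$ for large $X$. Theorem \ref{theorem1.2} then shows that the complement of $\grM(Q)$ contributes at most $X^{2d-2\sigma}J_{s-1}(X)\ll X^{2sd-K-\sigma}$. Thus, for some $\nu>0$,
$$X^{K-2sd}J_s(X)=\grC(Q)+O(X^{-\nu})\quad(X^\tau\le Q\le2X^\tau).$$
Comparing the two extreme values of $Q$ gives $\grC(2Q)-\grC(Q)\ll Q^{-\nu/\tau}$. Hence $\grC(Q)=\grC+O(Q^{-\nu/\tau})$ for some number $\grC$, and the asymptotic formula follows. Finally, $\grC>0$ by Theorem \ref{theorem3.1}.
\end{proof}

\end{document}
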